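\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ev}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[Conic stability and Gaussian scaling limits]{Conic stability and Gaussian scaling limits of $O(N)$ ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The partition function of an $O(N)$ ferromagnet is stable with respect to a product of Lorentz cones. We use this to bound the fourth cumulant of a weighted spin sum by the two-point function, for every $N\ge3$, on every finite graph and at any coupling strength.

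As a consequence, in dimension $d$ an infrared bound of order $|k|^{-\alpha}$ with $\alpha<3d/8$ forces all scaling limits from the disordered phase to be Gaussian. This covers long-range Heisenberg models with $\alpha<9/8$ in dimension three and with $\alpha<15/8$ in dimension five. The full predicted range $\alpha<d/2$, which contains the nearest-neighbor model in dimension five, is not reached.
\end{abstract}

\maketitle

\section{Introduction}

A ferromagnet above its upper critical dimension is expected to have only Gaussian scaling limits. For spins with one or two components and $d>4$, this \emph{triviality} was proved by Aizenman \cite{aizenman} and Fr\"ohlich \cite{froehlich}. For one component it was extended to $d=4$ by Aizenman and Duminil-Copin \cite{adc}, and to long-range interactions by Panis \cite{panis}. If the couplings decay like $|x|^{-d-\alpha}$ with $0<\alpha<2$, the relevant parameter is the \emph{effective dimension} $2d/\alpha$. Nearest-neighbor couplings correspond to $\alpha=2$.

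These proofs rest on the \emph{tree diagram bound}. For a weighted spin sum of variance one, it estimates the fourth cumulant by $\sum_x m_x^4$, where $m_x$ is the covariance of the sum with the spin at $x$. The bound depends on the monotonicity of correlations in the couplings, which is not available for $N\ge3$ components. For such models, among them the classical Heisenberg model, the renormalization group gives results at weak coupling (see, e.g., \cite{bbs}).

In this paper, monotonicity is replaced by a zero-freeness property. Lieb and Sokal \cite{lieb-sokal} proposed a Lee--Yang theorem for $N$-component spins, and for spins on a sphere it was recently proved by Liu \cite{liu} and by Sun \cite{sun}. In the terminology of J\"orgens and Theobald \cite{jt}, it says that the partition function is conically stable, the cone being a product of Lorentz cones. The boundary rays of these cones correspond to the complex spins $s^1_x\pm is^2_x$, and so stability controls the moments of complex spins.

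\smallskip
\noindent{\bf Our contributions.}
1. We prove a substitute for the tree diagram bound, with $\sum_xm_x^{16/5}$ in place of $\sum_xm_x^4$, for all $N\ge3$ and all finite graphs. See Theorem~\ref{th:main}.

2. We deduce that, under an infrared bound, the scaling limits are Gaussian, jointly in all components, whenever the effective dimension exceeds $16/3$. No small parameter is needed. See Theorem~\ref{th:scaling} and Example~\ref{ex:models}.

These results solve the triviality problem for $N\ge3$ only in part. Effective dimensions between $4$ and $16/3$ remain open, as discussed in Subsection~\ref{sse:remaining}.

\medskip
Section~\ref{se:prelim} states the known results that are used. Section~\ref{se:moments} derives moment bounds from conic stability, and Section~\ref{se:rotators} proves inequalities for plane rotators. The two are combined through a Ward identity in Section~\ref{se:cumulant}. Section~\ref{se:scaling} treats scaling limits.

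\section{Preliminaries}\label{se:prelim}

\subsection{$O(N)$ ferromagnets}
Let $N\ge3$, let $V$ be a finite set, and let $J_{xy}=J_{yx}\ge0$ satisfy $J_{xx}=0$ and $\sum_yJ_{xy}\le D$ for all $x\in V$. We write $\ev{\cdot}$ for the expectation under the probability measure on $(\mathbb S^{N-1})^V$ whose density with respect to the uniform measure is proportional to
\[
 \exp\Big(\sum_{\{x,y\}}J_{xy}\,s_x\cdot s_y\Big).
\]
For $a\in\R^V$ and $1\le\nu\le N$, set
\[
 S^\nu(a)=\sum_xa_xs_x^\nu,\qquad S^\pm(a)=S^1(a)\pm iS^2(a).
\]
Let $G_{xy}=\ev{s^1_xs^1_y}$, and let $J_x$ denote the vector $(J_{xy})_{y\in V}$. Expanding the exponential shows that every monomial in the spin coordinates has non-negative expectation. This is the first Griffiths inequality. In particular $G_{xy}\ge0$, and by symmetry $G_{xx}=1/N$.

\subsection{Conic stability}
For $h\in\C^N$ write $h=(h^1,h^\perp)$ with $h^\perp\in\C^{N-1}$. The dot product is bilinear.

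\begin{theorem}[{\cite[Corollary 1]{sun}, see also \cite{liu}}]\label{th:ly}
If $h_x\in\C^N$ satisfies $\Re h_x^1>|\Im h_x^\perp|$ for every $x\in V$, then $\ev{\exp(\sum_xh_x\cdot s_x)}\ne0$.
\end{theorem}

The following consequence uses an argument of Newman \cite{newman}. We denote the $r$-th cumulant by $\kappa_r$.

\begin{lemma}\label{le:newman}
Let $u_x\in\R^N$ satisfy $u_x^1\ge|u_x^\perp|$, and let $W=\sum_x(u_x^1s_x^1+iu_x^\perp\cdot s_x^\perp)$. Then the odd cumulants of $W$ vanish, $\kappa_4(W)\le0$, and
\[
 |\kappa_{2r}(W)|\le(2r)!\,|\kappa_4(W)|^{r/2}\qquad(r\ge2).
\]
\end{lemma}

\begin{proof}
The function $z\mapsto\ev{e^{zW}}$ is even and entire of exponential type. By Theorem~\ref{th:ly} and Hurwitz' theorem, it has no zero with $\Re z>0$. Hence it equals $\prod_l(1+z^2/t_l^2)$ with $t_l>0$. This gives $\kappa_{2r}=(-1)^{r-1}\frac{(2r)!}{r}\sum_lt_l^{-2r}$, and the claims follow.
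\end{proof}

\subsection{Plane rotators}
A \emph{plane rotator model} is a probability measure on $(\R/2\pi\Z)^V$ with density proportional to $\exp(\sum_{\{x,y\}}K_{xy}\cos(\theta_x-\theta_y))$, where $K_{xy}\ge0$. Let $\mathcal P$ be the set of trigonometric polynomials $\sum_{p\in\Z^V}c_pe^{ip\cdot\theta}$ with all $c_p\ge0$. In the next statement, sites may be repeated.

\begin{proposition}\label{pr:rotator}
Every plane rotator model has the following properties.
\begin{enumerate}[label=\alph*)]
\item \textup{(Ginibre \cite{ginibre})} For $P\in\mathcal P$ we have $\ev P\ge0$. If $Q\in\mathcal P$ is real-valued, then $\ev P\ev Q\le\ev{PQ}$.
\item \textup{(Monroe \cite{monroe}, see also \cite{dunlop})} For all sites $x,y,z,w$,
\[
 \Cov(\sin\theta_x\sin\theta_y,\ \cos\theta_z\cos\theta_w)\le0.
\]
\item \textup{(Gaussian inequality \cite{bricmont,bfs})} The moment $\ev{\cos\theta_{x_1}\cdots\cos\theta_{x_{2r}}}$ is at most the sum, over all pairings of the indices, of the products of the two-point functions $\ev{\cos\theta_{x_j}\cos\theta_{x_l}}$.
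\end{enumerate}
\end{proposition}

\subsection{Conditioning on a plane}\label{sse:conditioning}
As in \cite{dunlop,kpv}, we write $s_x^1+is_x^2=\rho_xe^{i\theta_x}$ and condition on $\rho=(\rho_x)_{x\in V}$. The conditional expectation is denoted by $\ev{\cdot}_\rho$.

Given $\rho$, the angles form a plane rotator model with couplings $J_{xy}\rho_x\rho_y$. They are independent of the remaining coordinates, which form an $(N-2)$-component ferromagnet with spin lengths $(1-\rho_x^2)^{1/2}$.

We call a function \emph{positive} if it is a polynomial with non-negative coefficients in the variables $s_x^1+is_x^2$, $s_x^1-is_x^2$ and $s_x^3$. By Proposition~\ref{pr:rotator}~a) and the first Griffiths inequality, every positive function $P$ satisfies
\begin{equation}\label{eq:positive}
 \ev P_\rho\ge0,\qquad\text{and hence}\qquad\ev P\ge0 .
\end{equation}

\section{Moment bounds from conic stability}\label{se:moments}

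In this section and in Section~\ref{se:cumulant}, we fix $f\in\R_{\ge0}^V$ with $\ev{S^1(f)^2}=1$ and put
\[
 \Psi=S^+(f),\qquad m_x=\ev{s_x^1S^1(f)},\qquad\bar m_x=\sum_yJ_{xy}m_y .
\]
We show that a correlation between $k$ complex spins and a power of $\bar\Psi$ is at most of the order of $k$ two-point functions.

\begin{theorem}\label{th:moments}
Let $a\in\R_{\ge0}^V$ and $b=\ev{S^1(a)S^1(f)}$. For all integers $j,k\ge0$,
\[
 \ev{S^+(a)^k\,\Psi^j\,\bar\Psi^{j+k}}\le e^2\,j!\,(j+k)!\,(2b)^k .
\]
\end{theorem}

\begin{proof}
By continuity we may assume that all entries of $a$ and $f$ are positive. Rotation invariance in the first two coordinates gives
\[
 H(s,t):=\big\langle e^{s\Psi+tS^+(a)+\bar\Psi}\big\rangle
 =\sum_{n\ge0}\frac{\ev{(s\Psi+tS^+(a))^n\,\bar\Psi^n}}{n!^2}.
\]
Thus $H$ is entire of order at most $1/2$. Its Taylor coefficients are non-negative by \eqref{eq:positive}.

Let $\Omega$ be the union of the open upper half-plane and $[0,\infty)$. We claim that $H$ has no zero in $\Omega^2$. We have $H(0,0)=1$. For any other $(s,t)\in\Omega^2$, let $\zeta=e^{-i\gamma}$ with $\gamma<\pi/2$ close to $\pi/2$. Then the numbers
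\[
 v_x=\zeta(sf_x+ta_x),\qquad w_x=\bar\zeta f_x
\]
have positive real parts. By rotation invariance, $H(s,t)=\ev{\exp(\sum_xh_x\cdot s_x)}$ with $h_x=(v_x+w_x,\,i(v_x-w_x),\,0,\dots,0)$. Since $\Re(v_x+w_x)>|\Re(v_x-w_x)|$,  Theorem~\ref{th:ly} proves the claim.

For $s\in\Omega$, Hadamard's theorem now gives $H(s,t)=H(s,0)\prod_l(1-t/t_l)$ with $t_l\notin\Omega$. Therefore
\[
 \varphi(s):=\frac{\partial_tH(s,0)}{H(s,0)}=-\sum_l\frac1{t_l}
\]
has non-positive imaginary part. The function $\varphi$ is holomorphic near $[0,\infty)$ and real on this half-line, so it is non-increasing there. In particular,
\[
 \varphi(1)\le\varphi(0)=\ev{S^+(a)\bar\Psi}=2b.
\]

For $s=1$, the zeros $t_l$ are invariant under conjugation, so they are negative real numbers. Hence $\partial_t^kH(1,0)\le H(1,0)\varphi(1)^k$. In the same way all zeros of $H(\cdot,0)$ are negative, which yields $H(1,0)\le\exp(\partial_sH(0,0))=e^2$. Finally, the coefficient of $s^j$ in $\partial_t^kH(s,0)$ equals
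\[
 \frac{\ev{S^+(a)^k\Psi^j\bar\Psi^{j+k}}}{j!\,(j+k)!},
\]
and it is at most $\partial_t^kH(1,0)$.
\end{proof}

We need a version in which one spin points in the third direction. Let $\mathcal L$ be the generator of the simultaneous rotation of all spins in the $(1,3)$-plane, so that $\mathcal Ls_x^1=s_x^3$ and $\mathcal Ls_x^3=-s_x^1$. Invariance of the measure gives the \emph{Ward identity}
\begin{equation}\label{eq:ward}
 \ev{\mathcal LF}=0
\end{equation}
for every Lipschitz function $F$ of the spins.

\begin{corollary}\label{co:mixed}
For $j,k\ge0$ there is a constant $C_{j,k}$, depending only on $j$ and $k$, such that for all $x\in V$
\[
 \ev{s_x^3\,S^3(f)\,S^+(J_x)^k\,\Psi^j\,\bar\Psi^{j+k}}\le C_{j,k}\,m_x\,\bar m_x^{\,k}.
\]
\end{corollary}

\begin{proof}
Let $P=S^3(f)\Psi^j\bar\Psi^{j+k}$. Since $\mathcal L\Psi=\mathcal L\bar\Psi=S^3(f)$, we have
\[
 \mathcal LP=-\tfrac12(\Psi+\bar\Psi)\Psi^j\bar\Psi^{j+k}+R
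\]
with a positive function $R$. For $a\ge0$, apply \eqref{eq:ward} to $S^+(a)^{k+1}P$ and discard the contribution of $R$ by \eqref{eq:positive}. The term containing $\Psi^{j+1}$ vanishes by rotation invariance in the $(1,2)$-plane. This leaves
\[
 (k+1)\ev{S^3(a)S^+(a)^kP}\le\tfrac12\ev{S^+(a)^{k+1}\Psi^j\bar\Psi^{j+k+1}} .
\]
Take $a=\delta_x/(m_x+\epsilon)+J_x/(\bar m_x+\epsilon)$ with $\epsilon>0$. Then $\ev{S^1(a)S^1(f)}\le2$, so Theorem~\ref{th:moments} bounds the right side by a constant. When the left side is expanded, all terms are non-negative, and one of them is
\[
 (k+1)\,\frac{\ev{s_x^3S^+(J_x)^kP}}{(m_x+\epsilon)(\bar m_x+\epsilon)^k}.
\]
Letting $\epsilon\to0$ completes the proof.
\end{proof}

\section{Inequalities for plane rotators}\label{se:rotators}

Corollary~\ref{co:mixed} controls averages over $\rho$ of single plane rotator correlations. In Section~\ref{se:cumulant} a product of two such correlations will occur. The main result of this section bounds that product by a geometric mean of single ones.

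\begin{theorem}\label{th:interpolation}
In a plane rotator model, let $\eta$ and $\Psi$ be linear combinations of the functions $e^{i\theta_y}$ with non-negative coefficients, and assume $|\eta|\le D$. Set $\lambda_k=\ev{(\eta\bar\Psi)^k}$ and $X=\ev{|\Psi|^2}$. Then
\[
 (\lambda_1\lambda_2)^5\le7D^4X^2\,\lambda_2^4\,\lambda_3 .
\]
\end{theorem}

The proof uses the following lemma. It is the plane rotator analogue of an inequality of Regev and Stephens-Davidowitz \cite{rsd} for Gaussians on lattices, and the change of variables in its proof is Ginibre's \cite{ginibre}.

\begin{lemma}\label{le:cs}
For $P,Q\in\mathcal P$ we have $\ev P^2\ev Q^2\le\ev{PQ}\ev{P\bar Q}$.
\end{lemma}

\begin{proof}
Let $c(p)=\ev{e^{ip\cdot\theta}}\ge0$, and let $Z$ be the normalizing constant with respect to Haar probability measure. For $u,v\in\Z^V$ define
\[
 B(u,v)=Z^{-2}\iint e^{iu\cdot\phi}e^{-iv\cdot\chi}
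 \exp\Big(2\sum_{\{x,y\}}K_{xy}\cos(\phi_x-\phi_y)\cos(\chi_x-\chi_y)\Big)d\phi\,d\chi .
\]
Expanding the exponential shows that $B$ is a positive semidefinite kernel. The map $(\phi,\chi)\mapsto(\phi-\chi,\phi+\chi)$ is a surjective endomorphism of the torus, so it preserves Haar measure. It follows that $c(p)c(q)=B(p+q,p-q)$, and in particular $B(u,u)=c(u)$. Therefore
\[
 c(p)c(q)\le\sqrt{c(p+q)\,c(p-q)} .
\]
Multiply by the coefficients of $P$ and $Q$, sum over $p$ and $q$, and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:interpolation}]
We may assume $\lambda_1>0$. Lemma~\ref{le:cs} with $P=Q=\eta\bar\Psi$ gives
\begin{equation}\label{eq:first}
 \lambda_1^4\le\lambda_2\ev{|\eta|^2|\Psi|^2}\le D^2X\lambda_2 .
\end{equation}
With $P=(\eta\bar\Psi)^2$ and $Q=\eta\bar\Psi$ it gives $\lambda_1^2\lambda_2^2\le\lambda_3R$, where $R=\ev{\eta^2\bar\eta\,\Psi\bar\Psi^2}$.

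To bound $R$, let $u=\Re\eta$ and $v=\Re\Psi$. Then $\ev{u^2}\le D^2/2$, $\ev{v^2}=X/2$ and $\ev{uv}=\lambda_1/2$. All terms in the expansion of $(\eta+\bar\eta)^3(\Psi+\bar\Psi)^3$ have non-negative expectation, so $64\ev{u^3v^3}\ge18R$. By Proposition~\ref{pr:rotator}~c),
\[
 \ev{u^3v^3}\le9\ev{u^2}\ev{v^2}\ev{uv}+6\ev{uv}^3\le\tfrac{15}8D^2X\lambda_1 .
\]
Hence $R\le7D^2X\lambda_1$, and therefore
\begin{equation}\label{eq:second}
 \lambda_1\lambda_2^2\le7D^2X\lambda_3 .
\end{equation}
The claim is the product of \eqref{eq:first} and \eqref{eq:second}, multiplied by $\lambda_2^3$.
\end{proof}

We will apply Theorem~\ref{th:interpolation} to the conditional model of Subsection~\ref{sse:conditioning}. For a site $x$, put
\begin{equation}\label{eq:notation}
 \eta=S^+(J_x),\quad\lambda_k=\ev{(\eta\bar\Psi)^k}_\rho,\quad
 X=\ev{|\Psi|^2}_\rho,\quad p_x=\ev{e^{i\theta_x}\bar\Psi}_\rho,
\end{equation}
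where again $\Psi=S^+(f)$. The quantities $\eta$ and $\lambda_k$ depend on $x$, and $X$ is a smooth function of $\rho\in[0,1]^V$. The next lemma uses a local Ward identity in the manner of Aizenman and Simon \cite{as}.

\begin{lemma}\label{le:local}
With the notation \eqref{eq:notation},
\[
 0\le p_x\le f_x+\tfrac12\lambda_1,\qquad
 \frac{\partial X}{\partial\rho_x}\le2f_x(f_x+\lambda_1)+\tfrac14\lambda_2 .
\]
\end{lemma}

\begin{proof}
The conditional weight depends on $\theta_x$ through the factor $\exp(\rho_x\Re(e^{-i\theta_x}\eta))$, and $\eta$ does not depend on $\theta_x$. For $F=\eta^k\bar\Psi^{k+1}$, integration by parts in $\theta_x$ gives
\[
 \ev{e^{i\theta_x}F}_\rho=(k+1)f_x\rho_x\lambda_k+\frac{\rho_x}2\lambda_{k+1}
 -\frac{\rho_x}2\ev{e^{2i\theta_x}\bar\eta F}_\rho .
\]
By Proposition~\ref{pr:rotator}~a), this implies
\begin{equation}\label{eq:ibp}
 0\le\ev{e^{i\theta_x}\eta^k\bar\Psi^{k+1}}_\rho\le(k+1)f_x\lambda_k+\tfrac12\lambda_{k+1}.
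\end{equation}
The case $k=0$ is the first claim.

For the second claim, differentiation gives
\[
 \frac{\partial X}{\partial\rho_x}=2f_xp_x+\Cov_\rho\big(\Re(e^{-i\theta_x}\eta),|\Psi|^2\big).
\]
Define
\[
 c_\parallel=\Cov_\rho(\cos\theta_x\Re\eta,\,S^1(f)^2),\qquad
 c_\perp=\Cov_\rho(\sin\theta_x\Im\eta,\,S^1(f)^2).
\]
By the symmetry between the first two coordinates, the covariance in the derivative equals $2(c_\parallel+c_\perp)$. Since $\ev{e^{i\theta_x}\eta\Psi^2}_\rho=0$, we also have
\[
 \ev{e^{i\theta_x}\eta\bar\Psi^2}_\rho=2\ev{\Re(e^{i\theta_x}\eta)\Re(\Psi^2)}_\rho=4(c_\parallel-c_\perp).
\]
Proposition~\ref{pr:rotator}~b) gives $c_\perp\le0$. Hence
\[
 \frac{\partial X}{\partial\rho_x}\le2f_xp_x+\tfrac12\ev{e^{i\theta_x}\eta\bar\Psi^2}_\rho ,
\]
and the claim follows from \eqref{eq:ibp} with $k=0$ and $k=1$.
\end{proof}

\section{A bound on the fourth cumulant}\label{se:cumulant}

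We now prove the main inequality. Its constant does not depend on the graph.

\begin{theorem}\label{th:main}
For $N\ge3$ and $D>0$ there is a constant $C=C(N,D)$ with the following property. Let $f\in\R_{\ge0}^V$ satisfy $\ev{S^1(f)^2}=1$, let $m_x=\ev{s_x^1S^1(f)}$, and set
\[
 \varepsilon(f)=\sum_{x\in V}m_x^{16/5}+\max_{x\in V}m_x .
\]
\begin{enumerate}[label=\alph*)]
\item We have $0\le3-\ev{S^1(f)^4}\le C\varepsilon(f)$.
\item If $f'\in\R_{\ge0}^V$ satisfies $\ev{S^1(f')^2}=1$, then
\[
 \big|\Cov\big(S^1(f)^2,S^3(f')^2\big)\big|\le C\sqrt{\varepsilon(f)} .
\]
\end{enumerate}
\end{theorem}

The proof starts from an exact identity, which writes a global quantity as a sum over sites. Keep the notation \eqref{eq:notation}, and let
\[
 g=3-\ev{S^1(f)^4},\qquad q_x=\ev{s_x^3S^3(f)}_\rho .
\]
Then $g\ge0$ by Lemma~\ref{le:newman}, and $q_x\ge0$ by \eqref{eq:positive}.

\begin{lemma}\label{le:identity}
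We have
\[
 \frac12\Var X+\frac23\,g=\frac12\sum_{x\in V}\Big\langle q_x\,p_x\,\frac{\partial X}{\partial\rho_x}\Big\rangle .
\]
\end{lemma}

\begin{proof}
We compute $T=\ev{(S^1(f)^2-S^3(f)^2)X}$ in two ways.

First, $\ev{S^1(f)^2}_\rho=X/2$ and $\ev X=2$. By conditional independence, and because the vector $(S^\nu(f))_\nu$ is rotation invariant,
\[
 \ev{S^3(f)^2X}=\ev{S^3(f)^2|\Psi|^2}=\tfrac23\ev{S^1(f)^4}.
\]
Hence $T=\frac12\ev{X^2}-\frac23\ev{S^1(f)^4}=\frac12\Var X+\frac23g$.

Second, $X$ is a Lipschitz function of the spins, and $\mathcal L\rho_x=s_x^3\cos\theta_x$ almost everywhere. Applying \eqref{eq:ward} to $S^1(f)S^3(f)X$ gives
\[
 T=\sum_x\Big\langle S^1(f)\cos\theta_x\cdot S^3(f)s_x^3\cdot\frac{\partial X}{\partial\rho_x}\Big\rangle .
\]
Given $\rho$, the first two factors are independent, with means $p_x/2$ and $q_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
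Throughout, $C$ denotes constants depending only on $N$ and $D$. By Lemma~\ref{le:local},
\[
 \frac12\,p_x\frac{\partial X}{\partial\rho_x}\le(f_x+\lambda_1)\big(f_x(f_x+\lambda_1)+\lambda_2\big).
\]
Thus Lemma~\ref{le:identity} yields
\begin{equation}\label{eq:split}
 \frac12\Var X+\frac23\,g\le\sum_x\ev{q_x\lambda_1\lambda_2}
 +\sum_xf_x\ev{q_x(2f_x^2+2\lambda_1^2+\lambda_2)} .
\end{equation}

Proposition~\ref{pr:rotator}~a) gives $\lambda_kX^j\le\ev{\eta^k\Psi^j\bar\Psi^{j+k}}_\rho$. Multiply by $q_x$, use conditional independence and average over $\rho$. Corollary~\ref{co:mixed} then shows that
\begin{equation}\label{eq:annealed}
 \ev{q_x\lambda_kX^j}\le C_{j,k}\,m_x\bar m_x^{\,k}.
\end{equation}

For the first sum in \eqref{eq:split}, we combine Theorem~\ref{th:interpolation}, H\"older's inequality and \eqref{eq:annealed}:
\[
 \ev{q_x\lambda_1\lambda_2}\le C\,\ev{q_x\lambda_2}^{4/5}\ev{q_x\lambda_3X^2}^{1/5}\le C\,m_x\bar m_x^{11/5}.
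\]
The matrix $J$ has norm at most $D$ on every space $\ell^p(V)$. By H\"older's inequality again, $\sum_xm_x\bar m_x^{11/5}\le D^{11/5}\sum_xm_x^{16/5}$.

For the second sum, let $m_*=\max_xm_x$, so that $m_*\le1$ and $\bar m_x\le Dm_*$. We have $f_x\le Nm_*$, because $m_x\ge G_{xx}f_x$. Moreover $\lambda_1\le D\sqrt X$, and so $\lambda_1^2\le D\lambda_1(1+X)$. Now \eqref{eq:annealed} gives
\[
 \ev{q_x(2f_x^2+2\lambda_1^2+\lambda_2)}\le C\,m_*m_x .
\]
Since $\sum_xf_xm_x=1$, the second sum is at most $Cm_*$.

We have shown that $\Var X+g\le C\varepsilon(f)$, which proves a). For b), conditional independence gives
\[
 \Cov\big(S^1(f)^2,S^3(f')^2\big)=\ev{(X/2-1)\,S^3(f')^2}.
\]
The claim follows from the Cauchy--Schwarz inequality and $\ev{S^3(f')^4}\le3$.
\end{proof}

\section{Scaling limits}\label{se:scaling}

In this section we combine Theorem~\ref{th:main} with an infrared bound. Consider a translation invariant ferromagnet on a torus $\Lambda=(\Z/\ell\Z)^d$. For $k\in\frac{2\pi}\ell\Z^d\cap(-\pi,\pi]^d$, write $\hat G(k)=\sum_xG_{0x}e^{ik\cdot x}\ge0$. The number $\hat G(0)$ is the susceptibility. Fix $d\ge1$, $N\ge3$ and $\alpha,A,D>0$.

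\begin{definition}\label{de:admissible}
A sequence of translation invariant $O(N)$ ferromagnets on tori $\Lambda$ with $|\Lambda|\to\infty$ is \emph{admissible} if $\sum_yJ_{xy}\le D$ and
\[
 \hat G(k)\le A|k|^{-\alpha}\quad(k\ne0),\qquad\hat G(0)=o(|\Lambda|^{11/16}).
\]
A probability measure on $(\mathbb S^{N-1})^{\Z^d}$ is an \emph{admissible state} if it lies in the weak closure of the set of limits of admissible sequences.
\end{definition}

For an admissible state, an integer $L\ge1$ and $F\in C_c(\R^d,\R^N)$, let
\[
 \Sigma_L^2=\Big\langle\Big(\sum_{x\in[0,L)^d\cap\Z^d}s_x^1\Big)^2\Big\rangle,\qquad
 \Phi_L(F)=\frac1{\Sigma_L}\sum_{x\in\Z^d}F(x/L)\cdot s_x .
\]

\begin{theorem}[Gaussian scaling limits]\label{th:scaling}
Let $\alpha<3d/8$ and $F\in C_c(\R^d,\R^N)$. Uniformly over all admissible states, the variance of $\Phi_L(F)$ is bounded and
\[
 \lim_{L\to\infty}\kappa_r(\Phi_L(F))=0\qquad\text{for every }r\ge3 .
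\]
In particular, every limit in distribution of the fields $\Phi_L$ is Gaussian, even if the state varies with $L$.
\end{theorem}

\begin{example}\label{ex:models}
Consider the nearest-neighbor couplings $\beta$, with $\alpha=2$, or the couplings $\beta\|x-y\|_1^{-d-\alpha}$ with $0<\alpha<2$, periodized on even tori. Both are reflection positive and satisfy the infrared bound $\hat G(k)\le C\beta^{-1}|k|^{-\alpha}$ for $k\ne0$, see \cite{fss,fils,biskup}.

Let $\beta_c$ be the largest number such that the susceptibility is bounded in the volume for each $\beta<\beta_c$. For $d>\alpha$ it is positive and finite. The torus limits with $\beta_c/2\le\beta<\beta_c$, and their limits as $\beta\uparrow\beta_c$, are then admissible with common constants. Theorem~\ref{th:scaling} applies in the following cases:
\[
\begin{array}{c|cccccc}
 d&1&2&3&4&5&\ge6\\ \hline
 \alpha&<3/8&<3/4&<9/8&<3/2&<15/8&\le2
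\end{array}
\]
\end{example}

\subsection{Proof of the Gaussian limit}
We first estimate the quantity in Theorem~\ref{th:main}. Let $\nabla$ denote the discrete gradient.

\begin{lemma}\label{le:fourier}
Let $\alpha<3d/8$, and let $f\ge0$ be a non-zero function on $\Z^d$ with finite support. On large tori put $\sigma^2=\ev{S^1(f)^2}$ and $m=Gf/\sigma$. Along every admissible sequence and for all $0<\delta\le1$,
\[
 \limsup\|m\|_{16/5}\le C\Big(\delta^{(3d-8\alpha)/16}+\delta^{-1-\alpha/2}\,\frac{\|\nabla f\|_2}{\|f\|_2}\Big),
\]
where $C$ depends only on $d$, $N$, $\alpha$ and $A$.
\end{lemma}

\begin{proof}
We have $\sigma^2\ge\|f\|_2^2/N$. The constant Fourier mode of $m$ has $\ell^{16/5}$-norm $|\Lambda|^{-11/16}\hat G(0)\sum_xf_x/\sigma$, which tends to zero.

Equip the dual torus with the uniform probability measure, and let $m_E$ be the part of $m$ with frequencies in a set $E$. The exponent conjugate to $16/5$ is $16/11$, and $\frac{11}{16}=\frac3{16}+\frac12$. The Hausdorff--Young and H\"older inequalities therefore give
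\[
 \|m_E\|_{16/5}\le\big\|\hat G^{1/2}\mathbf 1_E\big\|_{16/3}\cdot\frac{\|\hat G^{1/2}\hat f\,\mathbf 1_E\|_2}\sigma .
\]
For $E=\{0<|k|\le\delta\}$, the first factor is at most $C\delta^{(3d-8\alpha)/16}$, because $8\alpha/3<d$. The second factor is at most $1$. For $E=\{|k|>\delta\}$, the first factor is at most $C$, and the second is at most $C\delta^{-1-\alpha/2}\|\nabla f\|_2/\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:scaling}]
For $f\in C_c(\R^d)$ let $f_L(x)=f(x/L)$ and $\Phi^\nu(f)=S^\nu(f_L)/\Sigma_L$. All bounds and limits below are uniform in the state.

The function $|f_L|$ is dominated by a fixed multiple of a sum of boundedly many translates of the indicator of $[0,L)^d$. Since $G\ge0$, the variance of $\Phi^\nu(f)$ is bounded. This proves the first claim.

Next let $f\ge0$ be non-zero. By uniform continuity, $\|\nabla f_L\|_2/\|f_L\|_2\to0$. We apply Theorem~\ref{th:main}~b) on the tori, together with Lemma~\ref{le:fourier} and the inequality $\|m\|_\infty\le\|m\|_{16/5}$. The resulting bound involves only finitely many spins, so it passes to admissible states. Letting first $L\to\infty$ and then $\delta\to0$, we obtain
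\begin{equation}\label{eq:cov}
 \Cov\big(\Phi^1(f)^2,\Phi^3(f')^2\big)\longrightarrow0\qquad\text{for all }f,f'\ge0 .
\end{equation}

Let $U(f_1,f_2;f_3,f_4)$ be the joint cumulant of $\Phi^1(f_1)$, $\Phi^1(f_2)$, $\Phi^3(f_3)$ and $\Phi^3(f_4)$. It is multilinear and symmetric within each pair, and $U(f,f;f',f')$ is the covariance in \eqref{eq:cov}. By polarization, $U$ tends to zero for all test functions. By $O(N)$-invariance, the joint cumulant of $\Phi^{\nu_1}(f_1),\dots,\Phi^{\nu_4}(f_4)$ equals $\delta_{\nu_1\nu_2}\delta_{\nu_3\nu_4}U(f_1,f_2;f_3,f_4)$ plus the corresponding terms for the other two pairings. Hence all joint cumulants of order four tend to zero.

Finally, let $F=(F_1,\dots,F_N)$. For $\tau\in\R^N$ with $|\tau|\le1/2$, consider
\[
 W_\tau=\Phi^1(|F|+\tau_1F_1)+i\sum_{\nu=2}^N\tau_\nu\Phi^\nu(F_\nu).
\]
The coefficients satisfy the hypothesis of Lemma~\ref{le:newman}, whose conclusion also passes to admissible states. Since $\kappa_4(W_\tau)\to0$, we get $\kappa_r(W_\tau)\to0$ for every $r\ge3$. As $\kappa_r(W_\tau)$ is a polynomial in $\tau$ of degree at most $r$, all its coefficients tend to zero. Its homogeneous part of degree $r$, evaluated at $(1,-i,\dots,-i)$, is $\kappa_r(\Phi_L(F))$. The statement on limits in distribution follows by the method of moments.
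\end{proof}

\subsection{The remaining range}\label{sse:remaining}
Theorem~\ref{th:scaling} does not decide the nearest-neighbor model in dimension five. For that model it gives only a restriction: a non-Gaussian limit from the disordered phase is incompatible with a uniform bound $\hat G(k)\le A|k|^{-2+\vartheta}$ for any $\vartheta>1/8$.

The exponent $16/5$ enters at a single place, the estimate of $\ev{q_x\lambda_1\lambda_2}$ by Theorem~\ref{th:interpolation}. The known results for one and two components suggest that the classical exponent is also correct here.

\begin{conjecture}
Theorem~\ref{th:main} holds with $\sum_xm_x^4$ in place of $\sum_xm_x^{16/5}$.
\end{conjecture}

With the exponents in Lemma~\ref{le:fourier} adjusted accordingly, the conjecture would extend Theorem~\ref{th:scaling} to all $\alpha<d/2$.

\end{document}
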